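\documentclass[parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{unntheorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\udens}{\overline{\textnormal{dens}}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{On translation-invariant probability measures on discrete harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in every dimension, a translation-invariant probability measure on the harmonic functions on $\Z^d$ is carried by the constants. No moment or growth condition is imposed. For $d=2$ this follows from a Liouville theorem of L.~Buhovsky, A.~Logunov, E.~Malinnikova and M.~Sodin, which is false for $d\geq 3$. We also prove a substitute for that theorem in all dimensions, and we determine the difference equations with constant coefficients whose stationary solutions are all exponential sums.
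\end{abstract}

\section{Introduction and main results}

A function $u:\Z^d\to\C$ is called \textbf{harmonic} if
\[
\Delta u(x):=\sum_{|a|_1=1}\big(u(x+a)-u(x)\big)=0\qquad (x\in\Z^d).
\]
A random function on $\Z^d$ is called \textbf{stationary} if its distribution is invariant under all translations of the lattice. With $Q_N:=\{-N,\dots,N\}^d$, the \textbf{upper density} of a set $B\subset\Z^d$ is
\[
\udens(B):=\limsup_{N\to\infty}\frac{\#(B\cap Q_N)}{\#Q_N}.
\]
We are concerned with the question whether a stationary harmonic function can be non-constant. If $\E|u(0)|<\infty$, this is excluded by the equality case of Jensen's inequality, applied to a strictly convex Lipschitz function of $u$. In the continuous setting such an assumption cannot be dropped. B.~Weiss \cite{weiss} constructed translation-invariant probability measures on the non-constant entire functions, and real parts then give non-constant stationary harmonic functions on $\R^d$ for every $d\geq2$. The growth of these entire functions is studied in \cite{bgls}. On the planar lattice nothing of this kind exists, as one sees by combining the ergodic theorem with the following result from \cite{blms}.

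\begin{unntheorem}[Buhovsky, Logunov, Malinnikova, Sodin]
There is an $\varepsilon>0$ such that every harmonic function $u$ on $\Z^2$ with $\udens\{|u|>1\}<\varepsilon$ is constant.
\end{unntheorem}

A.~Bou-Rabee, W.~Cooperman and S.~Ganguly \cite{bcg} extended this theorem to periodic planar graphs by a topological argument. As is pointed out in \cite{blms}, it fails for $d\geq3$: if $\lambda+\lambda^{-1}=6$, then
\begin{equation}\label{plane}
u_0(x):=\begin{cases}(-1)^{x_1}\lambda^{x_3},&x_1=x_2,\\ 0,&x_1\neq x_2,\end{cases}
\end{equation}
is harmonic and vanishes off a hyperplane. For the same reason, unique continuation results such as those of L.~Li and L.~Zhang \cite{lizhang} on $\Z^3$ can only detect sets of density zero. Moreover, sums of multiples of translates of $u_0$ show that a harmonic function which is bounded on a set of density one may grow arbitrarily fast. To our knowledge, the question on stationary harmonic functions has remained open for every $d\geq 3$. Our main result answers it.

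\begin{theorem}\label{main}
For every $d\geq1$, a stationary harmonic function on $\Z^d$ is almost surely constant.
\end{theorem}

This is a special case of a result on general difference equations. Let $\T^d:=\R^d/2\pi\Z^d$. For a trigonometric polynomial $p(\xi)=\sum_a p_ae^{ia\cdot\xi}$ we put
\[
p(D)u(x):=\sum_a p_a\,u(x+a),\qquad Z(p):=\{\xi\in\T^d:p(\xi)=0\}.
\]
The Laplacian belongs to $p(\xi)=\sum_{j=1}^d(2\cos\xi_j-2)$, for which $Z(p)=\{0\}$. By an \textbf{exponential sum} we mean a finite linear combination of the functions $e_\xi(x):=e^{i\xi\cdot x}$, $\xi\in\T^d$.

\begin{theorem}\label{general}
Let $p$ be a trigonometric polynomial on $\T^d$.
\begin{enumerate}
\item[(1)] If $Z(p)$ is finite, then every stationary solution of $p(D)u=0$ is almost surely a linear combination of the functions $e_\xi$, $\xi\in Z(p)$. In particular, it vanishes if $Z(p)$ is empty.
\item[(2)] If $Z(p)$ is infinite, then there is a stationary solution of $p(D)u=0$ which almost surely is not an exponential sum.
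\end{enumerate}
\end{theorem}

From Theorem \ref{main} we will derive a deterministic statement. It says that a harmonic function which is bounded on a large portion of $\Z^d$ is asymptotically locally constant on a large portion of $\Z^d$.

\begin{theorem}\label{portion}
For every $d\geq1$ there is a constant $C_d$ such that every harmonic function $u$ on $\Z^d$ satisfies
\[
\udens\{x:|u(x+y)-u(x)|>\eta\}\leq C_d\;\udens\{x:|u(x)|>M\}
\]
for all $y\in\Z^d$ and all $\eta,M>0$.
\end{theorem}

The point is that $C_d$ does not depend on $y$, $\eta$ or $M$. For $d=2$ the theorem quoted above gives more. For $d\geq3$ the linear dependence on the density is optimal: if $u$ is the sum of the translates of $u_0$ by all multiples of $(n,0,\dots,0)$ and $y$ is the third unit vector, then both densities equal $1/(2n)$.

We record some further consequences. The \textbf{lattice free field} of mass $\mu\geq0$ is the Gibbs specification on $\R^{\Z^d}$ with formal Hamiltonian $\frac12\sum_{\{x,y\}}(\varphi(x)-\varphi(y))^2+\frac{\mu^2}{2}\sum_x\varphi(x)^2$, where the first sum runs over the edges. If $\mu>0$ or $d\geq3$, we write $\varphi_\mu$ for the centred Gaussian field with covariance $(\mu^2-\Delta)^{-1}$. Gibbs measures are not assumed to be tempered.

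\begin{corollary}\label{cons}
\begin{enumerate}
\item[(1)] A random harmonic function on $\Z^d$ with stationary gradient is almost surely affine.
\item[(2)] Let $\Gamma$ be a connected, locally finite graph with positive edge weights on which $\Z^d$ acts freely, preserving the weights and with finitely many orbits of vertices. Then every random harmonic function on $\Gamma$ with $\Z^d$-invariant distribution is almost surely constant.
\item[(3)] For $\mu>0$, the distribution of $\varphi_\mu$ is the only translation-invariant Gibbs measure of the lattice free field. For $\mu=0$ and $d\geq3$, the translation-invariant Gibbs measures are exactly the distributions of $\varphi_0+c$, where $c$ is a real random variable independent of $\varphi_0$.
\end{enumerate}
\end{corollary}

The method comes from the work of H.-P.~Beise \cite{beise} on frequently hypercyclic operators, which builds on that of S.~Shkarin \cite{shkarin}. There, a scalar orbit of an operator with finitely many unimodular spectral points is interpolated by an entire function. This function is split into exponentials with amplitudes of small exponential type, and the amplitudes have too few zeros to change much on a typical interval. What makes the idea useful here is that a count of zeros is blind to the size of a function, so that it can take the place of a moment condition.

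However, a stationary solution comes with no growth bound, so it cannot be interpolated directly. We therefore first multiply it by a polynomial that vanishes wherever the solution is large. This step is carried out in Section \ref{secmult}. Section \ref{secentire} treats the entire functions and ends with the proofs of the results stated above.

\section{Polynomial multipliers for solutions of difference equations}\label{secmult}

In this section we write a solution of $p(D)u=0$, outside a set of small density, as a quotient of two square integrable stationary functions with small spectra. The denominator plays the role of the error locator polynomial in the decoding algorithm of L.~Welch and E.~Berlekamp \cite{wb}. It is found by counting dimensions, as is customary in the polynomial method. Compare in particular the bounds of Z.~Nie and A.~Y.~Wang \cite{niewang} for finite degree Zariski closures, of which Lemma \ref{mult} may be seen as an $\ell^2$ version.

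We fix some notation. A stationary function $w$ with $\E|w(0)|^2<\infty$ has a \textbf{spectral measure} $\sigma_w$ on $\T^d$, defined by $\E\, w(x)\overline{w(0)}=\int e^{ix\cdot\xi}\,d\sigma_w(\xi)$. For absolutely summable $(c_a)$ we have
\begin{equation}\label{isom}
\E\Big|\sum_a c_a\,w(x+a)\Big|^2=\int_{\T^d}\Big|\sum_a c_ae^{ia\cdot\xi}\Big|^2d\sigma_w(\xi).
\end{equation}
The degree of a trigonometric polynomial $p$ is the largest $|a|_\infty$ with $p_a\neq0$. By $X_N$ we always denote a uniformly distributed point of $Q_N$ that is independent of all other random objects. Spaces of functions on $\Z^d$ carry the product topology. For fixed $b\in\Z^d$, the total variation distance between the distributions of $X_N$ and $X_N+b$ tends to zero. Hence, for any random functions $w_N$, every limit in distribution of $w_N(X_N+\cdot)$ is stationary.

Let $\widehat\C$ be the Riemann sphere. A \textbf{local limit} of a random or deterministic function $u:\Z^d\to\C$ is a random function $U:\Z^d\to\widehat\C$ that is the limit in distribution of $u(X_N+\cdot)$ along a subsequence. By compactness, every subsequence has a further subsequence that yields a local limit. A stationary function is its own local limit.

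\begin{lemma}\label{power}
If $p(D)u=0$ and $q$ is a polynomial in $d$ variables of total degree less than $k$, then $p(D)^k(qu)=0$.
\end{lemma}

\begin{proof}
We have $p(D)(qu)(x)=\sum_a p_a\,(q(x+a)-q(x))\,u(x+a)$. Each $u(\cdot+a)$ is again a solution, and each $q(\cdot+a)-q$ vanishes or has smaller degree than $q$. The assertion follows by induction on $k$.
\end{proof}

\begin{lemma}\label{mult}
Let $1\leq k\leq L$ be integers, $B\subset Q_L$ and $\gamma:=\frac12\big(\frac{k}{17L}\big)^d$. There is a random real polynomial $q$, of degree less than $k$ in each variable and vanishing on $B$, with the following properties. For every $x\in Q_L$ the value $q(x)$ is a centred Gaussian variable of variance at most $1$, and this variance is at least $\gamma$ for all but at most $\#B/\gamma$ points $x\in Q_L$.
\end{lemma}

\begin{proof}
Let $V\subset\ell^2(Q_L)$ be the space of real polynomials of degree less than $k$ in each variable, and let $W$ be the subspace of those that vanish on $B$. Extend an orthonormal basis $q_1,\dots,q_s$ of $W$ to an orthonormal basis $q_1,\dots,q_t$ of $V$, and put
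\[
K_W(x):=\sum_{j\leq s}q_j(x)^2,\qquad K_V(x):=\sum_{j\leq t}q_j(x)^2=\max_{r\in V\setminus\{0\}}\frac{r(x)^2}{\|r\|_{\ell^2(Q_L)}^2}.
\]
Let $q$ be the linear combination of $q_1,\dots,q_s$ with independent standard Gaussian coefficients. The variance of $q(x)$ is $K_W(x)\leq K_V(x)\leq1$, and
\[
\sum_{x\in Q_L}\big(K_V(x)-K_W(x)\big)=t-s\leq\#B.
\]
It is therefore enough to show that $K_V\geq2\gamma$ on $Q_L$.

Choose an odd $n$ with $k/2\leq n\leq k$. Then $\rho(\theta):=\sin(n\arcsin\theta)/(n\theta)$ is a polynomial of degree $n-1$ with $\rho(0)=1$ and $|\rho(\theta)|\leq\min\{1,1/(n|\theta|)\}$ on $[-1,1]$. For $x\in Q_L$, the polynomial $r(y):=\prod_{j=1}^d\rho((y_j-x_j)/(2L))$ belongs to $V$ and satisfies $r(x)=1$ and
\[
\|r\|^2_{\ell^2(Q_L)}\leq\Big(1+2\int_0^\infty\min\Big\{1,\frac{4L^2}{n^2\theta^2}\Big\}d\theta\Big)^d=\Big(1+\frac{8L}{n}\Big)^d\leq\Big(\frac{17L}{k}\Big)^d.\qedhere
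\]
\end{proof}

We will have to take $k$ proportional to $L$. The next lemma shows that a power of $p(D)$ of that order still localizes the spectrum, provided that the factor of proportionality is small.

\begin{lemma}\label{spec}
Let $p\not\equiv0$ be a trigonometric polynomial and $O\subset\T^d$ an open set containing $Z(p)$. Then all sufficiently small $\kappa>0$ have the following property. Let $w_N$ be random functions on $\Z^d$ such that
\[
p(D)^{\lfloor\kappa N\rfloor}w_N=0\qquad\text{and}\qquad S:=\sup_N\max_{x\in Q_{3N}}\E|w_N(x)|^2<\infty.
\]
If $w_N(X_N+\cdot)$ converges in distribution to $w$ along a subsequence, then $\E|w(0)|^2\leq S$ and $\sigma_w$ is concentrated on $O$.
\end{lemma}

\begin{proof}
Let $h:=|p|^2/\max|p|^2$, and let $R\geq1$ be an upper bound for its degree. Choose $\alpha\in(0,1)$ with $h\geq\alpha$ outside $O$, and let $\kappa\leq\alpha/(4R)$. With $k:=\lfloor\kappa N\rfloor$ and $m:=\lfloor N/R\rfloor$ we define
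\[
\phi_N:=\sum_{0\leq j<k}\binom mj h^j(1-h)^{m-j}.
\]
This is a trigonometric polynomial of degree at most $N$. By the binomial theorem, $1-\phi_N$ is divisible by $h^k$, and hence by $p^k$, so that
\begin{equation}\label{repro}
\phi_N(D)w_N=w_N.
\end{equation}
Further, $\phi_N(\xi)$ is the probability of fewer than $k$ successes in $m$ independent trials with success probability $h(\xi)$. Thus $0\leq\phi_N\leq1$. Since $k\leq\alpha(m+1)/4$, Chebyshev's inequality shows that $\phi_N\to0$ uniformly on $\{h\geq\alpha/2\}$.

Let $r$ be a trigonometric polynomial and let $N$ exceed its degree. Write $\widetilde w_N$ for the function that equals $w_N$ on $Q_{3N}$ and vanishes elsewhere. By (\ref{repro}), we have $r(D)w_N=(r\phi_N)(D)\widetilde w_N$ on $Q_N$. Plancherel's theorem gives
\[
\E|r(D)w_N(X_N)|^2\leq\frac{\E\|\widetilde w_N\|_{\ell^2}^2}{\#Q_N}\,\max|r\phi_N|^2\leq3^dS\,\max|r\phi_N|^2.
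\]
Second moments are lower semicontinuous under convergence in distribution. Therefore $\E|w(0)|^2\leq S$ and, by (\ref{isom}),
\[
\int|r|^2\,d\sigma_w\leq3^dS\sup_{\{h<\alpha/2\}}|r|^2,
\]
where a supremum over the empty set is $0$. By uniform approximation this holds for all continuous $r$. The choice $r=\max\{h-\alpha/2,0\}$ shows that $\sigma_w$ is concentrated on $\{h\leq\alpha/2\}\subset O$.
\end{proof}

\begin{proposition}\label{quot}
For every trigonometric polynomial $p\not\equiv0$ and every $\delta>0$ there is a constant $C(p,\delta)$ with the following property. Let $u$ be a random or deterministic solution of $p(D)u=0$, let $U$ be a local limit of $u$, let $M>0$, and put
\[
\varepsilon:=\limsup_{N\to\infty}\PP(|u(X_N)|>M).
\]
Then $U$ can be realized as the first component of a stationary triple $(U,f,g)$ of random functions on $\Z^d$ such that
\begin{enumerate}
\item[(a)] $f$ and $g$ have finite second moments, $\sigma_f$ is concentrated on $[-\delta,\delta]^d$, and $\sigma_g$ is concentrated on $Z(p)+[-\delta,\delta]^d$;
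\item[(b)] almost surely, for every $x$, we have $g(x)=0$ if $f(x)=0$, and $U(x)=g(x)/f(x)$ if $f(x)\neq0$;
\item[(c)] $\PP(f(0)=0)\leq C(p,\delta)\,\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1)$ so small that Lemma \ref{spec} applies both to $p$ with $O=Z(p)+(-\delta,\delta)^d$ and to the Laplacian with $O=(-\delta,\delta)^d$. For large $N$, and conditionally on $u$, let $q_N$ be the random polynomial of Lemma \ref{mult} for
\[
L=3N,\qquad k=\lfloor\kappa N/d\rfloor,\qquad B=B_N:=\{x\in Q_{3N}:|u(x)|>M\}.
\]
There are only finitely many possible sets $B_N$, so no question of measurability arises. The corresponding numbers $\gamma=\gamma_N$ converge to $\gamma_\infty:=\frac12(\kappa/(51d))^d$.

The total degree of $q_N$ is less than $\lfloor\kappa N\rfloor$. Lemma \ref{power}, applied to the harmonic function $1$ and to $u$, yields
\[
\Delta^{\lfloor\kappa N\rfloor}q_N=0,\qquad p(D)^{\lfloor\kappa N\rfloor}(q_Nu)=0.
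\]
On $Q_{3N}$ we have $\E|q_N|^2\leq1$ and $|q_Nu|\leq M|q_N|$. Consequently, the distributions of the triples $(u,q_N,q_Nu)(X_N+\cdot)$ form a tight sequence on $(\widehat\C\times\R\times\C)^{\Z^d}$. From the subsequence that defines $U$ we extract a further one along which they converge. The limit $(U,f,g)$ is stationary, and (a) follows from Lemma \ref{spec}.

On $Q_{3N}$, the triple $(u,q_N,q_Nu)$ takes its values in the closed set
\[
\{(s,0,0):s\in\widehat\C\}\cup\{(s,t,st):|s|\leq M,\ t\in\R\}.
\]
Hence so does $(U,f,g)$, which gives (b). Finally, for $\theta>0$, Lemma \ref{mult} implies
\[
\PP\big(|q_N(X_N)|<\theta\big)\leq\frac{\theta}{\sqrt{\gamma_N}}+\frac{\E\,\#B_N}{\gamma_N\,\#Q_N}.
\]
Thus $\PP(|f(0)|<\theta)\leq\theta/\sqrt{\gamma_\infty}+3^d\varepsilon/\gamma_\infty$. Letting $\theta\to0$, we obtain (c).
\end{proof}

\section{From stationary solutions to entire functions of exponential type}\label{secentire}

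For the Laplacian, Proposition \ref{quot} and (\ref{isom}) bound the gradient of $g$ in quadratic mean by a multiple of $\delta M$. This is of no use for Theorem \ref{main}, because $M$ has to be chosen after $\delta$ and nothing is known about the tail of $u(0)$. We need an estimate that does not involve the size of $g$, and we obtain it by counting zeros.

Recall that an entire function $H$ of one variable is of \textbf{exponential type at most $\tau$} if $\log|H(z)|\leq\tau|z|+o(|z|)$ as $|z|\to\infty$. The following lemma replaces the count of sign changes in \cite{beise}. It is a relative, on the real line, of the logarithmic difference estimates in \cite{cf} and \cite{hk}.

\begin{lemma}\label{slow}
There is an absolute constant $C_0$ such that, for $\tau>0$, $0<\eta\leq1$ and every entire function $H$ of exponential type at most $\tau$,
\[
\udens\{n\in\Z:|H(n+1)-H(n)|>\eta|H(n)|\}\leq C_0\,\tau/\eta.
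\]
\end{lemma}

Its proof uses a classical estimate of E.~Landau (cf. \cite[Section 3.9, Lemma $\alpha$]{titchmarsh}).

\begin{unntheorem}[Landau]
Let $H$ be holomorphic on $|z-z_0|\leq R$, and suppose that $|H(z)|<e^{\Lambda}|H(z_0)|$ there, where $\Lambda>1$. Let $z_1,\dots,z_\nu$ be the zeros of $H$ in $|z-z_0|\leq R/2$, repeated according to multiplicity. Then, with an absolute constant $A$,
\[
\Big|\frac{H'(z)}{H(z)}-\sum_{j=1}^\nu\frac1{z-z_j}\Big|\leq\frac{A\Lambda}{R}\qquad(|z-z_0|\leq R/4).
\]
\end{unntheorem}

\begin{proof}[Proof of Lemma \ref{slow}]
We first recall a classical weak type inequality. For arbitrary $z_1,\dots,z_\nu\in\C$ and $S(z):=\sum_j(z-z_j)^{-1}$, Lebesgue measure satisfies
\begin{equation}\label{weak}
\big|\{x\in\R:|S(x)|>\lambda\}\big|\leq4\pi\nu/\lambda\qquad(\lambda>0).
\end{equation}
Indeed, if all $\Imm z_j\leq0$, then $\Ree(iS)\geq0$ in the upper half plane. Hence $v:=\Ree\frac{iS}{iS+\lambda}$ is harmonic there, with $0\leq v\leq1$, and $v\geq1/2$ wherever $|S|\geq\lambda$. The Poisson formula gives $\int_\R v=\lim_{t\to\infty}\pi t\,v(it)=\pi\nu/\lambda$, which proves (\ref{weak}) with $2\pi$ in place of $4\pi$. The case that all $\Imm z_j>0$ is symmetric, and the general case follows by splitting $S$ into two sums.

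Now let $H\not\equiv0$ and fix $z_0$ with $H(z_0)\neq0$. For large $N$, Landau's estimate applies with $R=8N$ and $\Lambda=9\tau N$. Let $S$ be formed with the zeros that occur in it. By Jensen's formula their number satisfies $\nu\leq\Lambda/\log2\leq13\tau N$. We may assume that $9A\tau\leq\eta$, since otherwise the assertion is trivial for $C_0\geq9A$. Then
\begin{equation}\label{landau}
|H'/H-S|\leq\eta/8\qquad\text{on }[-N,N+1].
\end{equation}
From the integers $n\in[-N,N]$ we successively remove those for which
\begin{enumerate}
\item[(i)] $|n-z_j|\leq2$ for some $j$;
\item[(ii)] $\sum_j|n-z_j|^{-2}>\eta/32$;
\item[(iii)] $|S|>\eta/8$ on all of $[n,n+1]$.
\end{enumerate}
The first step removes at most $5\nu$ integers. For each $z\in\C$, the sum of $|n-z|^{-2}$ over the integers with $|n-z|>2$ is at most $3$, so the second step removes at most $96\nu/\eta$ integers. By (\ref{weak}), the third step removes at most $32\pi\nu/\eta$.

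Let $n$ be one of the remaining integers. On $[n,n+1]$ the function $H$ has no zeros, and $|x-z_j|\geq|n-z_j|/2$ for all $j$. Hence $|S'|\leq\eta/8$ on this interval. As $|S|\leq\eta/8$ at one of its points, we get $|S|\leq\eta/4$ throughout, and (\ref{landau}) gives $|H'/H|\leq\eta/2$. Therefore $|H(n+1)/H(n)-1|\leq e^{\eta/2}-1\leq\eta$. Since $\nu\leq13\tau N$, the lemma follows.
\end{proof}

For $\tau>0$ let $\Ex_\tau$ be the space of entire functions $H$ on $\C^d$ for which there are $C$ and $n$ with
\[
|H(z)|\leq C(1+|z|)^n\exp\big(\tau(|\Imm z_1|+\dots+|\Imm z_d|)\big)\qquad(z\in\C^d).
\]
These spaces are translation invariant, and $\Ex_\tau\cdot\Ex_{\tau'}\subset\Ex_{\tau+\tau'}$. By Carlson's theorem (cf. \cite[Section 9.2]{boas}), an entire function of one variable of exponential type less than $\pi$ that vanishes on the integers is zero. Applying this to one variable at a time, we see that
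\begin{equation}\label{carlson}
H\in\Ex_\tau,\quad\tau<\pi,\quad t\in\R^d,\quad H|_{t+\Z^d}=0\qquad\Longrightarrow\qquad H\equiv0.
\end{equation}

For $0<\delta<\pi/2$ we fix a smooth function $\chi$ on $\R^d$ that is supported in $[-2\delta,2\delta]^d$ and equals $1$ on $[-\delta,\delta]^d$, and we set $\psi(z):=(2\pi)^{-d}\int\chi(\xi)e^{iz\cdot\xi}d\xi$. The next result is our counterpart of the splitting used in \cite{beise}.

\begin{proposition}\label{split}
Let $\xi_1,\dots,\xi_m\in\T^d$ and $0<\delta<\pi/2$ be such that the cubes $\xi_j+[-2\delta,2\delta]^d$ are pairwise disjoint in $\T^d$. Let $g$ be a stationary function with finite second moment such that $\sigma_g$ is concentrated on the union of the cubes $\xi_j+[-\delta,\delta]^d$. Then, almost surely, the functions
\begin{equation}\label{ampl}
G_j(z):=\sum_{n\in\Z^d}g(n)\,e^{-i\xi_j\cdot n}\,\psi(z-n)\qquad(j=1,\dots,m)
\end{equation}
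belong to $\Ex_{2\delta}$, and $g=\sum_{j=1}^m e_{\xi_j}G_j$ on $\Z^d$. Moreover, for $y\in\Z^d$ and $0<\eta\leq1$,
\begin{equation}\label{ratio}
\PP\big(|G_j(y)-G_j(0)|>\eta|G_j(0)|\big)\leq2C_0\,\delta\,|y|_1/\eta.
\end{equation}
\end{proposition}

\begin{proof}
The sum $\sum_n|g(n)|^2(1+|n|)^{-d-1}$ has finite expectation, so $g$ almost surely grows at most polynomially. For every $l$ we have the Paley--Wiener estimate $|\psi(z)|\leq C_l(1+|z|)^{-l}\exp(2\delta\sum_i|\Imm z_i|)$. Hence (\ref{ampl}) converges locally uniformly, and $G_j\in\Ex_{2\delta}$.

Regard $\chi$ as a function on $\T^d$. For $x\in\Z^d$ we have
\[
e_{\xi_j}(x)G_j(x)=\sum_n\psi(n)e^{i\xi_j\cdot n}g(x-n),\qquad\sum_n\psi(n)e^{i\xi_j\cdot n}e^{-in\cdot\xi}=\chi(\xi-\xi_j).
\]
Since $\sum_j\chi(\xi-\xi_j)=1$ for $\sigma_g$-almost every $\xi$, the asserted decomposition of $g$ follows from (\ref{isom}).

If $g$ is replaced by $g(\cdot+b)$ with $b\in\Z^d$, then $G_j$ is replaced by $e^{i\xi_j\cdot b}G_j(\cdot+b)$. The events
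\[
A_n:=\big\{|G_j((n+1)y)-G_j(ny)|>\eta|G_j(ny)|\big\}\qquad(n\in\Z)
\]
therefore all have the same probability. We may assume $y\neq0$. The function $\zeta\mapsto G_j(\zeta y)$ is of exponential type at most $2\delta|y|_1$. By Fatou's lemma and Lemma \ref{slow},
\[
\PP(A_0)\leq\E\limsup_{N\to\infty}\frac1{2N+1}\sum_{|n|\leq N}1_{A_n}\leq2C_0\,\delta\,|y|_1/\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
Theorem \ref{main} is contained in part (1) of Theorem \ref{general}, which we prove first. Let $u$ be a stationary solution. In Proposition \ref{quot}, the function $U$ then has the distribution of $u$, and $\varepsilon=\PP(|u(0)|>M)$ tends to zero as $M\to\infty$. If $Z(p)$ is empty, then $g=0$ by (a). Hence $\PP(u(0)\neq0)\leq C(p,\delta)\varepsilon$ for every $M$, and $u=0$ almost surely.

Now let $Z(p)=\{\xi_1,\dots,\xi_m\}$ with $m\geq1$. Let $Q=Q_n$ be so large that $e_{\xi_1},\dots,e_{\xi_m}$ are linearly independent on $Q$. Denote their span in $\C^Q$ by $\mathcal S$ and the maximum norm on $\C^Q$ by $\|\cdot\|$. There is a $K\geq1$ such that $\sum_j|c_j|\leq K\|\sum_jc_je_{\xi_j}\|$ for all $c\in\C^m$. Fix $0<\eta\leq1/(8K)$.

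We first choose $\delta>0$ so small that Proposition \ref{split} applies to $\xi_1,\dots,\xi_m$ and that
\[
(m+1)\sum_{y\in Q}2C_0\,\delta\,|y|_1/\eta\leq\eta.
\]
Then we choose $M$ so large that $C(p,\delta)\,\PP(|u(0)|>M)\leq\eta$. Let $(U,f,g)$ be the triple given by Proposition \ref{quot}. Proposition \ref{split} provides the functions $G_1,\dots,G_m$ for $g$ and, applied with the single frequency $0$, an entire function $F$ that interpolates $f$. By (\ref{ratio}), with probability at least $1-2\eta$ we have $F(0)\neq0$ and
\[
|H(y)-H(0)|\leq\eta|H(0)|\qquad\text{for all }y\in Q,\ H\in\{F,G_1,\dots,G_m\}.
\]
On this event $F$ has no zeros on $Q$. With $c_j:=G_j(0)/F(0)$ we obtain, for $y\in Q$,
\[
U(y)=\sum_{j=1}^me_{\xi_j}(y)\frac{G_j(y)}{F(y)},\qquad\Big|\frac{G_j(y)}{F(y)}-c_j\Big|\leq\frac{2\eta}{1-\eta}|c_j|\leq4\eta|c_j|.
\]
Thus $s:=\sum_jc_je_{\xi_j}$ satisfies $\|U-s\|\leq4K\eta\|s\|\leq\|s\|/2$. In particular $\|s\|\leq2\|U\|$, and we conclude that
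\[
\PP\big(\dist(u|_Q,\mathcal S)\leq8K\eta\,\|u|_Q\|\big)\geq1-2\eta.
\]
This statement no longer involves $\delta$ or $M$. Letting $\eta\to0$ shows that $u|_Q\in\mathcal S$ almost surely. This holds for all large cubes $Q$, and by linear independence the coefficients do not depend on $Q$. Part (1) is proved.

For (2), note that $Z(p)$ is a real algebraic subset of a product of circles, so it has finitely many connected components. Being infinite and compact, it is therefore uncountable and carries a probability measure $\sigma$ without atoms. Put $c(y):=\int e^{iy\cdot\xi}d\sigma(\xi)$, and let $u$ be the circularly symmetric stationary Gaussian function with $\sigma_u=\sigma$. By (\ref{isom}) it solves $p(D)u=0$. The average of $u(x+y)\overline{u(x)}$ over $x\in Q_N$ has mean $c(y)$ and variance
\[
(\#Q_N)^{-2}\sum_{x,x'\in Q_N}|c(x-x')|^2,
\]
which tends to zero by Wiener's lemma. Along a subsequence, these averages thus converge almost surely to $c(y)$ for all $y$. For an exponential sum they converge to the Fourier coefficients of a finitely supported measure. Hence $u$ almost surely is not an exponential sum.
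\end{proof}

In the situation of Theorem \ref{portion}, a local limit may take the value $\infty$ with positive probability, so that Theorem \ref{main} does not apply to it. We extend it to a meromorphic function and move the lattice off the poles.

\begin{proof}[Proof of Theorem \ref{portion}]
Let $p$ be the trigonometric polynomial with $p(D)=\Delta$, and put
\[
\delta:=\frac1{2d+1},\qquad C_d:=2C(p,\delta),\qquad\varepsilon:=\udens\{|u|>M\}.
\]
Choose a subsequence along which $\PP(|u(X_N+y)-u(X_N)|>\eta)$ tends to its upper limit and which defines a local limit $U$. Let $(U,f,g)$ be as in Proposition \ref{quot}, and let $F,G\in\Ex_{2\delta}$ be the functions (\ref{ampl}) that interpolate $f$ and $g$. The joint distribution of $F$ and $G$ is invariant under translations by $\Z^d$.

With $I:=\{a\in\Z^d:|a|_1\leq1\}$ we consider
\[
H(z):=\sum_{a\in I}p_a\,G(z+a)\prod_{b\in I\setminus\{a\}}F(z+b).
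\]
Each term is a product of $2d+1$ functions from $\Ex_{2\delta}$, so $H\in\Ex_2$. We claim that $H$ almost surely vanishes on $\Z^d$. The vectors $(s_a)\in\widehat\C^I$ that have an infinite entry or satisfy $\sum_ap_as_a=0$ form a closed set. Hence, almost surely, $\Delta U(x)=0$ whenever $U$ is finite on $x+I$. If $f$ has no zero on $x+I$, then (b) gives
\[
H(x)=\Delta U(x)\prod_{b\in I}f(x+b)=0.
\]
If $f(x+b)=0$ for some $b\in I$, then also $g(x+b)=0$, and every term of $H(x)$ vanishes. This proves the claim, and (\ref{carlson}) yields $H\equiv0$.

Let $t$ be uniformly distributed in $[0,1]^d$ and independent of $(U,f,g)$. If $F\not\equiv0$, then the real zeros of $F$ form a Lebesgue null set, so almost surely $F$ has no zeros on $t+\Z^d$. We define
\[
w(x):=\frac{G(x+t)}{F(x+t)}\qquad(x\in\Z^d)
\]
in this case, and $w:=0$ if $F\equiv0$. Then $w$ is a stationary function with values in $\C$, and it is harmonic because $H\equiv0$. By Theorem \ref{main}, it is almost surely equal to a random constant $c$. If $F\not\equiv0$, it follows that $G-cF$ vanishes on $t+\Z^d$, and hence everywhere by (\ref{carlson}).

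Consequently, almost surely, $U(x)=c$ at all points $x$ with $f(x)\neq0$. By (c), we have $U(0)=U(y)\in\C$ with probability at least $1-C_d\varepsilon$. The set $\{(s,s')\in\C^2:|s-s'|<\eta\}$ is open in $\widehat\C^2$. Along our subsequence we thus obtain
\[
\liminf\PP\big(|u(X_N+y)-u(X_N)|<\eta\big)\geq1-C_d\,\varepsilon,
\]
which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cons}]
For (1), apply Theorem \ref{main} to each of the $d$ partial differences.

In (2), a choice of representatives of the orbits identifies a function $u$ on $\Gamma$ with a tuple $(u_1,\dots,u_s)$ of functions on $\Z^d$. The weighted Laplacian becomes $L(D)$ for an $s\times s$ matrix $L$ of trigonometric polynomials. Put $p:=\det L$. If $p(\xi)=0$, then there is a harmonic function $h\neq0$ on $\Gamma$ that is multiplied by $e^{i\xi\cdot x}$ under translation by $x$. Its modulus attains a maximum, so $h$ is constant and $\xi=0$. Thus $Z(p)\subset\{0\}$. If $u$ is harmonic, multiplication by the adjugate matrix of $L$ gives $p(D)u_j=0$ for all $j$. By Theorem \ref{general}, an invariant random harmonic function is therefore almost surely constant on each orbit. By the maximum principle it is constant.

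For (3) we use the known description of all Gibbs measures of the lattice free field (cf. \cite[Chapter 13]{georgii}). If $\mu>0$ or $d\geq3$, they are exactly the distributions of $\varphi_\mu+h$, where $h$ is a real random solution of $\Delta h=\mu^2h$ that is independent of $\varphi_\mu$. The characteristic functional of $\varphi_\mu+h$ is the product of those of the two summands, and the one of $\varphi_\mu$ is translation invariant and has no zeros. Hence $\varphi_\mu+h$ is stationary if and only if $h$ is. By Theorem \ref{general}, this means that $h=0$ if $\mu>0$, and that $h$ is constant if $\mu=0$.
\end{proof}

Theorem \ref{portion} compares values of $u$ at a bounded distance only, and Theorem \ref{general} does not describe the stationary solutions when $Z(p)$ is infinite. Our arguments leave the following open.

\begin{question}
\begin{enumerate}
\item[(a)] Let $d\geq3$, and let $u$ be a harmonic function on $\Z^d$ that is bounded outside a set of small upper density. Is there a single constant $c$ such that $u(x)\to c$ as $|x|\to\infty$ outside a set of small upper density?
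\item[(b)] Let $p$ and $r$ be trigonometric polynomials with $Z(p)\subset Z(r)$. Does every stationary solution of $p(D)u=0$ satisfy $r(D)u=0$?
\end{enumerate}
\end{question}

\end{document}
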